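\documentclass[11pt]{amsart}
\usepackage{fullpage, amsthm, amsmath, amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\LL}{\mathsf L}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{ppn}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}

\title{Weak--Strong and Generic Uniqueness for $C^{1,\alpha}$ Anisotropic Conductivities with Partial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the anisotropic Calder\'on problem in dimension $n\ge3$ for metrics of class $C^{1,\alpha}$, with $\alpha>0$ arbitrarily small and with data on an arbitrary open part of the boundary. Two such manifolds with the same data are shown to be isometric as soon as one of the two conformal classes has log-Lipschitz first derivatives on a connected dense open set. Nothing more is assumed about the other metric. As a consequence, a generic $C^{1,\alpha}$ metric is determined by its data.
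\end{abstract}

\maketitle

\section{Introduction}

Calder\'on \cite{cald} asked whether the conductivity of a body can be found from electrical measurements at its surface. When $n\ge3$, a conductivity matrix $\sigma$ is the same thing as a Riemannian metric $g$, through $\sigma=|g|^{1/2}g^{-1}$, and the question takes the following form.

Let $(M,g)$ be a compact connected Riemannian manifold with boundary, and let $\Gamma\subset\partial M$ be open and nonempty. For $f\in C_c^\infty(\Gamma)$ let $u^f$ solve
\[
\Delta_gu^f=0\quad\text{in }M,\qquad u^f=f\quad\text{on }\partial M.
\]
The local Dirichlet--to--Neumann map is given by
\[
\la\Lambda_{g,\Gamma}f,f\ra=\int_M|\nabla u^f|_g^2\,dV_g .
\]
One wants to recover $(M,g)$ from $\Lambda_{g,\Gamma}$, up to an isometry fixing $\Gamma$.

For scalar conductivities in Euclidean space with full data, uniqueness is due to Sylvester and Uhlmann \cite{su}. It was extended to $C^1$ and Lipschitz conductivities in \cite{ht,cr}, and recently to rougher classes in \cite{cjlt1,liu}. It fails for bounded measurable conductivities \cite{oa2}. Partial data results begin with \cite{bu,ksu}, and conductivities with about $3/2$ derivatives are treated in \cite{knu,ku}. Rodriguez \cite{rod} proved such a result on the admissible manifolds of \cite{dksu}. There the metric is known, the conductivity is in $W^{3/2+\eta,2n}$, and the current is measured on about half of the boundary.

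Unknown metrics were first recovered in the real-analytic class \cite{leu,lau}. Rigidity near Euclidean and conformally Euclidean metrics is proved in \cite{lin,ms}. The recent preprint \cite{oa1} solves the problem for two $C^\infty$ metrics and arbitrary $\Gamma$; see \cite{cjlt2} for potentials. Its proof interpolates against higher derivatives of both metrics. On the other hand, uniqueness with local data fails for H\"older continuous metrics \cite{dkn}.

In this paper we work with metrics that have barely more than one derivative. Fix $0<\alpha<1$.

\begin{defn}
A $C^{1,\alpha}$ metric $g$ is \emph{regular} at a point if, in a smooth chart near that point, it is conformal to a metric $g_*$ with
\[
|\partial g_*(x)-\partial g_*(y)|\le C|x-y|\log(1/|x-y|).
\]
\end{defn}

This allows $g_*$ in the Zygmund class $C^2_*$, which is what a bound on the Ricci curvature gives in harmonic coordinates. The conformal factor need only be $C^{1,\alpha}$. Our main result is the following.

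\begin{thm}\label{thm1}
Let $M_1,M_2$ be compact connected smooth manifolds of dimension $n\ge3$ whose boundaries share a nonempty open set $\Gamma$. Let $g_1,g_2$ be $C^{1,\alpha}$ metrics on them. Suppose that $g_1$ is regular on a connected dense open subset of $M_1$ that meets $\Gamma$. If $\Lambda_{g_1,\Gamma}=\Lambda_{g_2,\Gamma}$, then there is an isometry $F:(M_1,g_1)\to(M_2,g_2)$ with $F|_\Gamma=\mathrm{id}$.
\end{thm}

Since $g_2$ is arbitrary, the theorem also gives uniqueness for most metrics that are nowhere regular. Let $\mathcal M^\alpha$ be the set of metrics on $M$ that lie in the $C^{1,\alpha}$ closure of the smooth tensors. This is a Baire space.

\begin{thm}\label{thm2}
Let $n\ge3$. For every $\alpha\in(0,1)$ there is a dense $G_\delta$ set $\mathcal U\subset\mathcal M^\alpha$ with the following property. If $g\in\mathcal U$, if $g'$ is any metric on $M$ of class $C^{1,\alpha'}$ for some $\alpha'>0$, and if $\Lambda_{g,\Gamma}=\Lambda_{g',\Gamma}$, then $g$ and $g'$ are isometric by a map fixing $\Gamma$.
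\end{thm}

We also obtain a scalar result. As $W^{3/2+\eta,2n}\subset C^{1,\alpha}$ for small $\alpha$, it contains the theorem of \cite{rod} and removes all its geometric hypotheses.

\begin{thm}\label{thm3}
Let $(M,g)$ be smooth, $n\ge3$, and let $\gamma_1,\gamma_2\in C^{1,\alpha}(M)$ be positive. If the operators $\diver_g(\gamma_j\nabla_g)$ have the same local Dirichlet--to--Neumann map on $\Gamma$, then $\gamma_1=\gamma_2$.
\end{thm}

We do not settle the case of two arbitrary $C^{1,\alpha}$ metrics. The regularity of $g_1$ is used once, to make the curvature negative by a conformal change of controlled size.

The frame of the proof is taken from \cite{oa1}. One continues a mixed Green kernel towards the diagonal, and uses it to transfer $g_1$-harmonic functions to $g_2$-harmonic ones. Locality of the transfer and closeness of the metrics then improve each other. The global step also follows \cite{oa1} and \cite{lau,lls}. Three further ingredients let us work at low regularity.
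\begin{enumerate}
\item We measure locality with Gaussian weights of width $h$, and prove an estimate in the style of H\"ormander's $\bar\partial$ theory \cite{hor} for a pair of commuting Laplacians. It tolerates rough perturbations of size $h^{1+a}$.
\item Locality at scale $s$ forces the conformal classes to agree to order $s^{1+2a}$, for every $\alpha>0$.
\item The transfer is invertible, and a blow-up argument based on this fact removes all polynomial losses from the estimates.
\end{enumerate}

Section 2 contains the Carleman estimates and Section 3 the continuation of kernels. In Section 4 we prove a local uniqueness theorem. Theorems \ref{thm1}--\ref{thm3} are deduced in Section 5, and two auxiliary lemmas are proved in Appendix A. We use freely three classical facts about elliptic equations with Lipschitz coefficients: unique continuation \cite{aks}, the Runge approximation property that follows from it, and H\"older propagation of smallness in the interior \cite{arrv}.

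\section{Carleman Estimates}

In this section $C,c$ depend only on $n$, and norms are $L^2$ norms. On a product of two Riemannian manifolds, the indices $1,2$ refer to the variables $x,y$. For a weight $\phi$ with Hessian $H$ we write
\[
e^\phi\Delta_je^{-\phi}=S_j-A_j,\qquad S_j=\Delta_j+|\nabla_j\phi|^2,\qquad A_j=2\nabla_j\phi\cdot\nabla_j+\Delta_j\phi .
\]
Here $S_j$ is symmetric and $A_j$ is antisymmetric. For compactly supported real $v,w$, integration by parts gives
\begin{multline}\label{rellich}
\la[A_k,S_j]v,w\ra=\int 2H(\nabla_jv,\nabla_kw)+2H(\nabla_jw,\nabla_kv)\\
+4H(\nabla_j\phi,\nabla_k\phi)vw-(\Delta_k\phi)\Delta_j(vw).
\end{multline}
We begin with a single variable.

\begin{lem}\label{one}
Let the metric be $C^1$ and let $\phi\in C^2$. Suppose that $\Hess\phi\ge m>0$ and $|\Delta\phi-b|\le cm$ for some constant $b$. Then for compactly supported $w\in H^2$,
\[
m^2\|w\|^2+m\|\nabla w\|^2+m\||\nabla\phi|w\|^2\le C\|e^\phi\Delta e^{-\phi}w\|^2 .
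\]
\end{lem}

\begin{proof}
The square on the right equals $\|Sw\|^2+\|Aw\|^2+\la[A,S]w,w\ra$. We insert \eqref{rellich}; the resulting identity holds at this regularity by approximation. The Hessian terms give at least $4m(\|\nabla w\|^2+\||\nabla\phi|w\|^2)$. This controls $m^2\|w\|^2$, because $nm\|w\|^2\le\int(\Delta\phi)w^2\le2\|\nabla w\|\||\nabla\phi|w\|$. In the last term of \eqref{rellich} we may replace $\Delta\phi$ by $\Delta\phi-b$. It is then absorbed, since $|\Delta(w^2)|\le2|\nabla w|^2+2|\nabla\phi|^2w^2+2|w||Sw|$.
\end{proof}

Now let $G$ be a smooth metric in dimension $n\ge3$, with distance $d$, and let $Y$ be a compact set. Let $R\ge1$ and $\gamma,\kappa>0$ satisfy $\gamma R\le1$ and $\kappa R\le c\gamma$. We assume the following.
\begin{itemize}
\item For $y\in Y$, the map $\exp_y$ is a diffeomorphism on the ball of radius $2R$, and the sectional curvature there lies in $[-\kappa,-\gamma^2]$.
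\item Every unit speed geodesic leaves $Y$ within time $1/\gamma$.
\end{itemize}
Let $\LL_1$ act in $x$ and $\LL_2$ in $y$, where
\begin{equation}\label{pert}
\LL_j=\diver_G((I+E_j)\nabla_G)+q_j,\qquad E_j\text{ symmetric},\qquad |E_j|+|\nabla E_j|+|q_j|\le c\gamma .
\end{equation}
Put $\Theta=d(x,y)^2/2$ and $P_j=e^\Theta\LL_je^{-\Theta}$. For pairs $v=(v_1,v_2)$ define the elliptic system
\[
\mathcal Dv=(P_1v_1+P_2v_2,\ P_1^*v_2-P_2^*v_1).
\]

\begin{ppn}\label{pair}
For $H^2$ functions with compact support in $\{y\in Y,\ d<R\}$ we have
\begin{align}
\gamma\|v\|&\le C\|\mathcal Dv\|,\label{est2}\\
\|\nabla_jw\|+\|\la d\ra w\|&\le C\|P_jw\|.\label{est1}
\end{align}
For $j=1$, \eqref{est1} holds for each fixed $y$. It remains true if $\Theta$ is replaced by $\Theta-\omega$, where $|\nabla_1\omega|\le cd$ and $|\nabla_1^2\omega|\le c$.
\end{ppn}

\begin{proof}
Assume first that $\LL_j=\Delta_j$. Identify the tangent spaces at $x$ and $y$ by parallel transport, and put $z=\nabla_1\Theta=-\nabla_2\Theta$, so that $|z|=d$. Since $\kappa R^2\le c$, the second variation formula gives
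\begin{gather*}
H(V,V)=|V_1-V_2|^2+\mathcal R(V,V),\\
c\gamma^2(|z\wedge V_1|^2+|z\wedge V_2|^2)\le\mathcal R(V,V)\le C\kappa d^2|V|^2 .
\end{gather*}
In particular $\rho_j=\Delta_j\Theta-n$ lies in $[0,C\kappa d^2]$, and \eqref{est1} follows from Lemma \ref{one}.

The fields $X_j=\nabla_j\Theta$ move the endpoints along the geodesic that joins them. Hence $H(X_j,X_k)=d^2$ and $[X_1,X_2]=X_2-X_1$, so $[A_1,A_2]=2(A_2-A_1)$. As $P_1$ and $P_2$ commute, $[P_k^*,P_j]=2[A_k,S_j-A_j]$, and
\[
\|\mathcal Dv\|^2=\sum_{j,k}\|P_j^*v_k\|^2+2\sum_{j,k}\la[A_k,S_j-A_j]v_j,v_k\ra .
\]
Write $v_1=p+q$, $v_2=p-q$, $\nabla_\pm=\nabla_1\pm\nabla_2$, $P_\pm=P_1\pm P_2$ and $\Box=\Delta_1-\Delta_2$. Note that $P_-^*=\Box+A_1-A_2$. We insert \eqref{rellich}. Apart from $\mathcal R$, its first two terms contribute
\[
8\|\nabla_-p\|^2+8\|\nabla_+q\|^2-16\la\Box q,p\ra .
\]
Its third term contributes $32\|dp\|^2$, and the commutators $[A_k,A_j]$ contribute $-16\la(A_1-A_2)q,p\ra$. Thus, with $V=(\nabla_1q,-\nabla_2q)$,
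\begin{multline}\label{ident}
\|\mathcal Dv\|^2=\sum_\pm\big(\|P_\pm^*p\|^2+\|P_\pm^*q\|^2\big)+8\big(\|\nabla_-p\|^2+4\|dp\|^2\big)+8\|\nabla_+q\|^2\\
-16\la P_-^*q,p\ra+8\int\mathcal R(V,V)+\mathrm{Err}.
\end{multline}
Here $\mathrm{Err}$ consists of the $\mathcal R$ terms that contain $\nabla p$, and of $-2\sum\int\rho_k\Delta_j(v_jv_k)$.

Since $2n\|p\|^2\le-\int(X_1+X_2)p^2$, we have $4n\|p\|^2\le\|\nabla_-p\|^2+4\|dp\|^2$. Also
\[
16|\la P_-^*q,p\ra|\le\tfrac45\|P_-^*q\|^2+80\|p\|^2 .
\]
This term is absorbed because $80<32n$, which is where $n\ge3$ enters. Next, $\|\nabla_jp\|^2=\|dp\|^2-\la P_j^*p,p\ra$. So the terms of \eqref{ident} before the integral are bounded below by $c\mathcal E^2$, where
\[
\mathcal E^2=\sum\|P_j^*v_k\|^2+\|\nabla p\|^2+\|\la d\ra p\|^2+\|\nabla_+q\|^2 .
\]

Put $\mathcal N=\|\la d\ra\nabla v\|+\|\la d\ra^2v\|$. The part of $\mathrm{Err}$ that does not contain $p$ is $-2\int(\rho_1-\rho_2)\Box(q^2)$, and
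\[
\Box(q^2)=2\nabla_+q\cdot\nabla_-q+2q\big(P_-^*q-2z\cdot\nabla_+q-(\rho_1-\rho_2)q\big).
\]
In the other terms we use $|\Delta_jw|\le|P_j^*w|+C\la d\ra|\nabla w|+C\la d\ra^2|w|$. We obtain $|\mathrm{Err}|\le C\kappa R\,\mathcal E(\mathcal E+\mathcal N)+C\kappa^2\mathcal N^2$, and therefore
\begin{equation}\label{lower}
\|\mathcal Dv\|^2\ge c\mathcal E^2+c\gamma^2\sum_j\|z\wedge\nabla_jq\|^2-C\kappa^2R^2\mathcal N^2 .
\end{equation}

We claim that the first two terms control $\gamma^2\mathcal N^2$. For $p$ this is clear from $\gamma R\le1$. For $q$, use the identity
\[
\|P_j^*q\|^2=\|S_jq\|^2+\|A_jq\|^2-\la[A_j,S_j]q,q\ra
\]
together with $\|\nabla_jq\|^2=\|dq\|^2-\la P_j^*q,q\ra$. They give $\|z\cdot\nabla_jq\|\le C(\|P_j^*q\|+\|\la d\ra q\|)$. Moreover
\[
\|d^2q\|^2=\|z\cdot\nabla_jq\|^2+\|z\wedge\nabla_j q\|^2+\la P_j^*q,d^2q\ra+O(\|\la d\ra q\|^2).
\]
Hence
\[
\|\la d\ra^2q\|+\|\la d\ra\nabla_jq\|\le C(\|z\wedge\nabla_jq\|+\|P_j^*q\|+\|q\|).
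\]
Finally, $d^{-1}z\cdot\nabla_+$ generates the geodesic flow, and the product measure is comparable to the Liouville measure. Poincar\'e's inequality along flow lines gives $\gamma\|q\|\le C\|\nabla_+q\|$. This proves the claim.

As $\kappa R\le c\gamma$, the last term of \eqref{lower} is absorbed. With Bochner's formula we get
\[
\gamma(\|\nabla^2v\|+\mathcal N)\le C\|\mathcal Dv\|.
\]
Passing to the operators \eqref{pert} changes $\mathcal Dv$ by at most $Cc\gamma(\|\nabla^2v\|+\mathcal N)$. This proves \eqref{est2}. The same perturbation is harmless in \eqref{est1}, because $\gamma R\le1$ and $\|\nabla_j^2w\|\le C\|P_jw\|+CR(\|\nabla_jw\|+\|\la d\ra w\|)$.
\end{proof}

\section{Continuation of Kernels}

Let $g_1,g_2$ be $C^{1,\alpha}$ metrics on open subsets of $\R^n$, and put $\sigma_j=|g_j|^{1/2}g_j^{-1}$ and $L_j=\diver(\sigma_j\nabla)$. A \emph{joint solution} is a continuous function $K(x,y)$ with $L_1K=0$ in $x$ and $L_2K=0$ in $y$. The first lemma is a cross theorem; compare \cite{zer,oa1}.

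\begin{lem}\label{cross}
Let $X',X''\subset X$ and $Y',Y''\subset Y$ be bounded open sets. Let $X''$ and $Y''$ be connected and meet $X'$ and $Y'$ respectively. Suppose that solutions of $L_1u=0$ on $X$ and of $L_2v=0$ on $Y$ satisfy
\[
\sup_{X''}|u|\le C_0\|u\|_{L^2(X')}^{\vartheta_1}\|u\|_{L^2(X)}^{1-\vartheta_1},\qquad
\sup_{Y''}|v|\le C_0\|v\|_{L^2(Y')}^{\vartheta_2}\|v\|_{L^2(Y)}^{1-\vartheta_2},
\]
with $\vartheta=\vartheta_1+\vartheta_2-1>0$. Then a joint solution on $(X\times Y')\cup(X'\times Y)$ that is bounded by $1$ continues to $X''\times Y''$, with bound $CC_0^2/\vartheta$.
\end{lem}

\begin{proof}
Fix $y\in Y''$. By Hahn--Banach there are $\mu_i\in L^2(Y')$, $i\ge0$, such that for all solutions $v$
\[
\|\mu_i\|\le C_0e^{i(1-\vartheta_2)},\qquad \Big|v(y)-\int v\mu_i\Big|\le C_0e^{-i\vartheta_2}\|v\|_{L^2(Y)} .
\]
The functions $K_i=\int K(\cdot,y')\mu_i(y')\,dy'$ are solutions on $X$ of size $CC_0e^{i(1-\vartheta_2)}$. On $X'$ they are within $CC_0e^{-i\vartheta_2}$ of $K(\cdot,y)$. Hence $|K_{i+1}-K_i|\le CC_0^2e^{-i\vartheta}$ on $X''$, and the limit $\tilde K(\cdot,y)$ continues $K(\cdot,y)$.

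Normal families and unique continuation show that $\tilde K$ is continuous. For a test function $\varphi$, the integral $\int\tilde K(x,y)L_2\varphi(y)\,dy$ is a solution in $x$ that vanishes on $X'\cap X''$. So it vanishes on $X''$.
\end{proof}

Next we continue across strictly convex hypersurfaces, keeping track of constants.

\begin{lem}\label{hartogs}
There is $C_0=C_0(n)$ such that the following holds for small $\theta>0$. Let $G=e^{2\omega}g_0$ be smooth, with $\frac12I\le g_0\le2I$ and $\|g_0\|_{C^2},\|d\omega\|_{C^1}\le1/\theta$. Let $g_j=c_jg_j'$, with $|\partial\log c_j|\le1/\theta$ and $\|g_j'-g_0\|_{C^1}\le\theta^{C_0}$. On a ball $B(p,\theta)\subset\R^{2n}$ let $\Theta$ satisfy
\[
\Hess_{G\oplus G}\Theta\ge\theta I,\qquad|\partial_x\Theta|,|\partial_y\Theta|\ge\theta,\qquad|\partial\Theta|,|\partial^2\Theta|\le1/\theta .
\]
Then a joint solution on $B(p,\theta)\cap\{\Theta>\Theta(p)\}$ that is bounded by $1$ continues to $B(p,\theta^{C_0})$, with bound $\theta^{-C_0}$.
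\end{lem}

\begin{proof}
In each factor make a quadratic change of variables, so that the Christoffel symbols of $G$ vanish at the centre. Then make a linear change that magnifies a ball of radius about $\theta^{C}$ to the unit ball $B_1$. After multiplying $\Theta-\Theta(p)$ by a constant, we can arrange that on $B_1\times B_1$
\[
\Theta\ge x_n+y_n+4\vartheta(|x|^2+|y|^2),\qquad\partial_{x_n}\Theta>0,
\]
where $\vartheta$ is a fixed power of $\theta$. Indeed, at radius $\varrho$ the available convexity is $\varrho\theta^{C'}$, while the first derivatives of the normalised metrics $\tilde g_j=\mathrm{const}\cdot e^{2\omega}g_j'$ are at most $\varrho\theta^{-C'}(\varrho+\theta^{C_0})$. So we may also assume $|\tilde g_j-I|\le c$ and $|\partial\tilde g_j|\le c\vartheta$. Up to a positive factor, $L_j$ is $\Delta_{\tilde g_j}$ plus a first order term with coefficient at most $1$.

Put $\phi=x_n+\vartheta|x|^2$ and
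\[
X=B_1\cap\{\phi>-\vartheta\},\quad X'=X\cap\{x_n+4\vartheta|x|^2>\vartheta-\vartheta^3\},\quad X''=B_{0.9}\cap\{\phi>-\vartheta^4\}.
\]
On $X$ we have $x_n+4\vartheta|x|^2>-\vartheta+\vartheta^3$, as one sees by treating $|x|\ge0.9\vartheta$ and $|x|<0.9\vartheta$ separately. Hence $\Theta>0$ on $(X\times X')\cup(X'\times X)$. Also $|x|^2\le2/3$ on $X\setminus X'$.

Apply Lemma \ref{one} with the weight $\tau\phi$, $\tau\ge C/\vartheta$, and a cutoff that varies within distance $C\vartheta^4$ of $\partial(X\setminus X')$. For solutions of either equation we get
\[
\sup_{X''}|u|\le\vartheta^{-C}\big(e^{\tau(\vartheta-\vartheta^3/2)}\|u\|_{L^2(X')}+e^{-\tau(\vartheta-\vartheta^3/4)}\|u\|_{L^2(X)}\big).
\]
Optimising in $\tau$ gives the hypothesis of Lemma \ref{cross}, with exponents at least $\frac12+\vartheta^2/16$. The continuation agrees with $K$ on $\{\Theta>0\}$ near the centre, by unique continuation in the $x_n$ direction.
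\end{proof}

We use this lemma by \emph{sliding}. Suppose that $K$ is known on $\{\Theta>t_1\}$ in some region, and on $\{\Theta>t_2\}$ near the boundary of that region, where $t_1-t_2\le1/\theta$. Suppose that the lemma applies at all other points of $\{t_2\le\Theta\le t_1\}$. Using it along a whole level set lowers the level by $\theta^{C}$. So $K$ continues to $\{\Theta>t_2\}$, and its bound is multiplied by at most $\exp(\theta^{-C})$.

The local continuations agree on overlaps by unique continuation. They also agree with the values already known. Indeed, in both our applications the relevant slices of the domain are connected and contain an open set on which $K$ is prescribed.

\section{Transfer Operators}

This section proves the following local theorem.

\begin{thm}\label{local}
Let $g_1,g_2$ be $C^{1,\alpha}$ metrics near $0\in\R^n$, $n\ge3$, with $g_1$ regular at $0$. Suppose that some coordinate system near $0$ is harmonic for both. Let $G_1,G_2$ be symmetric fundamental solutions of $-L_1,-L_2$ near $0$, with $|G_j|\le C|x-y|^{2-n}$. If $g_1=g_2$ on an open ball $V$ with $0\in\partial V$, and $G_1=G_2$ on $V\times V$, then $g_1=g_2$ near $0$.
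\end{thm}

After a linear change of variables we may assume $g_*(0)=g_1(0)=g_2(0)=I$. We may also take $V$ to be a ball in $\{x_n<0\}$. Now replace $g_j(x)$ by $g_j(\varsigma x)$ and rescale $G_j$ accordingly. As $\varsigma\to0$, on any fixed ball the metrics tend to $I$ in their norms, and the normalised harmonic coordinates tend to the identity in $C^{2,\alpha}$. The ball $V$ tends to the half-space.

Put $a=\alpha/100$. We choose, in this order, constants $\beta\ll a$, then $\eta\ll\beta$, then a small $s_0$, all depending only on $n$ and $\alpha$. Last we choose $\varsigma$.

\subsection{Construction of the transfer}

Define $K=G_1(x,y)$ for $y\in V$ and $K=G_2(x,y)$ for $x\in V$. This is a joint solution off the diagonal.

\begin{lem}\label{start}
For small $\varsigma$, $K$ continues to $\{x,y\in B_6:|x-y|>s_0/4\}$. As $\varsigma\to0$, the differences $K-G_j$ tend to $0$ locally uniformly there.
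\end{lem}

\begin{proof}
Let $R$ be large. Apply Lemma \ref{cross} with $X=\{R/4<|x|<4R\}$, $X''=\{R/2<|x|<2R\}$, and a ball $X'\subset X\cap V$ of radius comparable to $R$. In the second variable take $Y=B_{R/8}$, $Y'=Y\cap V$ and $Y''=B_{cR}$. The exponent $\vartheta_1>0$ does not depend on $R$. Iterating the scale invariant inequality
\[
\sup_{B_{\rho/2}}|v|\le C_\rho\|v\|_{L^2(Y')}^{\vartheta}\sup_{B_\rho}|v|^{1-\vartheta}
\]
shows that $\vartheta_2\to1$ as $c\to0$. So $K$ continues to $X''\times B_{cR}$, and likewise to $B_{cR}\times X''$, with $c$ independent of $R$.

Let $x^*=(x+e_n)/|x+e_n|^2$, and let $G$ be the flat metric $|dx^*|^2$. We slide with
\[
\Theta=|x^*-y^*|^2+\mu(|x^*|^2+|y^*|^2)
\]
in the region where $|x|,|y|<R$ and $|x^*|,|y^*|<2$. We start above $\sup\Theta$ and stop at the level $10\mu$. On $\{\Theta\ge10\mu\}$ we have $|x^*-y^*|^2\ge2\mu$, so both partial gradients are nonzero.

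The kernel is known near the boundary of the region. If $|x^*|>4/3$, then $x\in V$. If $|x|>R/2$, then $|y|<cR$, provided $R$ is large in terms of $\mu$. The same holds with $x$ and $y$ exchanged. After adding the known set $\{|x^*|>4/3\}$, the slices are complements of unions of two convex sets, and so are connected.

Lemma \ref{hartogs} thus applies with a fixed $\theta$ once $\varsigma$ is small. Taking $\mu$ small gives the continuation, with a bound independent of $\varsigma$. Any limit of $K-G_j$ is harmonic in each variable and vanishes on an open set, so it is zero.
\end{proof}

For a solution of $L_1u=0$ on $B_4$ and $y\in B_3$, define
\begin{equation}\label{defT}
Tu(y)=-\int K(x,y)L_1(\chi u)(x)\,dx ,
\end{equation}
where $\chi\in C_c^\infty(B(y,s_0))$ equals $1$ on $B(y,s_0/2)$. The value does not depend on $\chi$. Hence $L_2Tu=0$, and $Tu=u$ on $V$. Define $T'$ in the same way with the roles of the metrics exchanged. By unique continuation, $T'Tu=u$, and $T,T'$ fix the affine functions of the harmonic coordinates.

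By Runge approximation, a bound for $Tu(y)$ by the values of $u$ on a ball extends $u\mapsto Tu(y)$ to all solutions defined near the closure of that ball. We use these extensions without comment. Put
\[
\|u\|_{y,s}=\sup_{|x-y|<s^\beta}|u(x)|e^{-|x-y|^2/s^2}.
\]

\begin{defn}
A point $y\in B_2$ is \emph{$s$-good} if $|Tu(y)-u(y)|\le\|u\|_{y,s}$ for all solutions $u$, and the same holds for $T'$. We let $\Psi(y)$ be the supremum of $\log(1/s)$ over such $s$.
\end{defn}

An $s$-good point is $s'$-good for $s'>s$. By Lemma \ref{start}, we may fix $\varsigma$ so that $\Psi\ge\Psi_0:=\log(1/s_0)$ on $B_2$. On $V$ we have $\Psi=\infty$. Our aim is to show that $\Psi=\infty$ near $0$.

\subsection{Two consequences of locality}

In this subsection we use the harmonic coordinates. This changes $s$ in $\|u\|_{y,s}$ by a bounded factor, which is harmless. Then $\partial_k\sigma_j^{kl}=0$ and $L_j=\sigma_j^{kl}\partial_k\partial_l$. Lemma \ref{bers} provides solutions $u_{p,y}$ that behave near $y$ like a given harmonic polynomial $p$. Put
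\[
c_*=\tfrac1n\tr(\sigma_1^{-1}\sigma_2),\qquad D=c_*\sigma_1-\sigma_2 .
\]

\begin{lem}\label{close}
If $s$ is small and all points of $B(y_0,s^{1/5})$ are $s$-good, then $|D(y_0)|\le s^{1+2a}$ and $|\partial D(y_0)|\le s^{2a}$.
\end{lem}

\begin{proof}
Put $\delta=\alpha/16$ and fix $m\ge2/\delta$. Since $T$ fixes affine functions, at an $s$-good point
\begin{equation}\label{second}
|Tu(y)-u(y)|\le Cs^2\sup_x|\partial^2u(x)|e^{-|x-y|^2/Cs^2}.
\end{equation}
Fix $y_1\in B(y_0,s^{1/5}/2)$ and normalise $\sigma_1(y_1)=I$. For $s^{1-\delta}\le\ell\le s^{1/4}$ we use the variable $\xi=(x-y_1)/\ell$, and we put
\[
\nu=s/\ell,\qquad\mathcal M=\sup_{B(y_1,2s^{1/4})}|D|,\qquad\mathfrak e=s^{1+\delta/2}+s^{2\delta}\mathcal M .
\]
Below, $O(\mathfrak e)$ refers to some fixed negative Sobolev norm on the unit ball.

For each harmonic polynomial $p(\xi)$ of degree at most $m+1$, Lemma \ref{bers} gives a solution $u_p$ with $|\partial^2(u_p-p)|\le C|p|\ell^{1-\delta/2}(1+|\xi|)^m$. Let $w_p=Tu_p-u_p$. Then $|w_p|\le C\nu^2|p|$ by \eqref{second}, and $\partial_k\partial_l(\sigma_2^{kl}w_p)=D^{kl}\partial_k\partial_lu_p$. Since $\sigma_2=c_*(y_1)I+O(\ell+\mathcal M)$,
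\begin{equation}\label{flat}
c_*(y_1)\Delta w_p=D^{kl}\partial_k\partial_lp+O(\mathfrak e).
\end{equation}

For $\zeta\in\mathbb C^n$ with $\zeta\cdot\zeta=0$, let $p_k=(\zeta\cdot\xi)^k/k!$ and $a_k(\xi,\zeta)=w_{p_k(\cdot-\xi)}(\xi)$. Then $w_{p_j}=\sum_ka_kp_{j-k}$. Also $a_0=a_1=0$ and $|a_k|\le C\nu^2$. By \eqref{second},
\[
|a_{m+1}|\le C\nu^2(\nu^{m-1}+\ell^{1-\delta/2})\le C\mathfrak e .
\]
Induction on $j$ in \eqref{flat} now yields
\begin{equation}\label{chain}
c_*(y_1)\Delta a_2=D(\zeta,\zeta)+O(\mathfrak e),\qquad 2\zeta\cdot\nabla a_k=-\Delta a_{k+1}+O(\mathfrak e)\quad(2\le k\le m).
\end{equation}

We regard $a_k$ as taking values in the degree $k$ part of $\mathbb C[\zeta]/(\zeta\cdot\zeta)$. For $n\ge3$ this ring is an integral domain. So the symbol of $\zeta\cdot\nabla$ is injective at every nonzero complex frequency. Apply the Nullstellensatz to its maximal minors, as in \cite{smith}. It follows that all derivatives of $a_k$ of some high order are combinations of derivatives of $\zeta\cdot\nabla a_k$.

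Descending from $k=m$ in \eqref{chain}, we find $N$ with $\partial^ND(\zeta,\zeta)=O(\mathfrak e)$. These values determine the trace-free part of $D$. Its trace is $O(\ell\mathcal M)$, because $\tr(\sigma_1^{-1}D)=0$. Thus $\partial^ND=O(\mathfrak e)$.

Take a mollifier $\varphi$ whose moments of orders $1,\dots,N$ vanish. We have shown that
\[
|D*(\varphi_\ell-\varphi_{\ell/2})(y_1)|\le C\mathfrak e
\]
throughout the range of $\ell$. For $\ell=s^{1/4}$, \eqref{chain} gives $|D*\varphi_\ell(y_1)|\le C(s^{3/2}+\mathfrak e)$. For $\ell\sim s^{1-\delta}$ we have $|D-D*\varphi_\ell|\le C\ell^{1+\alpha}\le Cs^{1+\delta}$. Summing over dyadic $\ell$,
\[
|D(y_1)|\le s^{1+\delta/3}+s^\delta\sup_{B(y_1,2s^{1/4})}|D| .
\]
A bounded number of iterations gives $|D|\le Cs^{1+\delta/3}$ on $B(y_0,s)$. Then $|\partial D(y_0)|\le C(s^{\delta/3}+s^\alpha)$. Since $2a<\delta/3$, the lemma follows.
\end{proof}

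\begin{lem}\label{finite}
Given $C_1$ and $\delta>0$, the following holds for small $h$. Suppose that every $y\in B(y_0,h^{\beta/2})$ is $h^{3/4}$-good and satisfies $|Tu(y)|\le h^{-C_1}\|u\|_{y,h}$, and likewise for $T'$. Then $y_0$ is $h^{1-\delta}$-good.
\end{lem}

\begin{proof}
Choose $m$ with $m\delta/2\ge C_1+2$, and let $t\ge h^{1-\delta/2}$. By Lemma \ref{bers}, a solution can be written as $u=\sum_{k\le m}u_{p_k,y}+\tilde u$, with
\[
|p_k|\le Ct^{-k}\|u\|_{y,t},\qquad\|\tilde u\|_{y,h}\le C(h/t)^m\|u\|_{y,t}.
\]
Hence
\begin{equation}\label{order}
\Big|Tu(y)-u(y)-\sum_{k=2}^mTu_{p_k,y}(y)\Big|\le h\|u\|_{y,t}.
\end{equation}
Let $\varrho(y)$ be the least number such that $|Tu_{p,y}(y)|\le\varrho^k|p|$ for all $p$ homogeneous of degree $k\in[2,m]$, and likewise for $T'$. Goodness gives $\varrho\le Ch^{3/4}$. By \eqref{order} it suffices to show that $\varrho(y_0)\le h^{1-\delta/2}$.

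Suppose that this fails along a sequence $h\to0$; the metrics may vary along it. We use the doubling argument of \cite{pqs}. Move repeatedly to a point within distance $\varrho\log(1/h)$ at which $\varrho$ is more than twice as large. This ends at a point $y_1$ with $t:=\varrho(y_1)>h^{1-\delta/2}$ and $\varrho\le2t$ on $B(y_1,t\log(1/h))$. Rescale by $t$ about $y_1$ and normalise $\sigma_1(y_1)=I$. By Lemma \ref{close}, both operators tend to multiples of $\Delta$.

For a harmonic polynomial $p$ of any degree, let $u_p$ be the rescaled solution of Lemma \ref{bers} that tends to $p$. By \eqref{order}, $Tu_p$ grows at most polynomially on $|\xi|\le\log(1/h)$, uniformly in $h$. Along a subsequence it converges, for every $p$, to an entire harmonic function $T_\infty p$.

For $q$ homogeneous of degree $k$, put $a_k(\xi)q=T_\infty(q(\cdot-\xi))(\xi)$. The expansion coefficients of a convergent sequence of solutions converge to the Taylor coefficients of the limit. So \eqref{order} shows that $a_0=1$, $a_1=0$, all $a_k$ are bounded, and $a_k=0$ for $k>m$.

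The $a_k$ are constant. Indeed, suppose that those of lower order are. Then $a_k(\xi)q$ differs from $T_\infty q$ by a constant coefficient operator applied to $q$. So it is a bounded harmonic function, and hence constant. The same argument for $T'$ gives constants $a_k'$.

For $|\xi|\ge\log(1/h)$ we have $|Tu_p|\le h^{-C}$, and the Gaussian weight dominates this. So $\|Tu_p\|_{y_1,t}$ is bounded, and we can pass to the limit in $T'Tu_p=u_p$ at $y_1$. Take $p=(\zeta\cdot\xi)^j/j!$ with $\zeta$ null, and write $a_k(\zeta)$ for the value of $a_k$ on the $k$th of these polynomials. We get
\[
\Big(\sum_{k\le m}a_k(\zeta)\tau^k\Big)\Big(\sum_{k\le m}a_k'(\zeta)\tau^k\Big)=1
\]
as polynomials in $\tau$. Thus both factors are constant. The powers of null linear forms span the harmonic polynomials, so $a_k=a_k'=0$ for $k\ge1$. This contradicts $\varrho(y_1)=t$.
\end{proof}

\subsection{Improvement of locality}

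We return to the original coordinates.

\begin{ppn}\label{improve}
Let $y_0\in B_1$, $\Psi_*\ge\Psi_0/2$ and $1/\Psi_*\le L\le\eta^2$, and let $e$ be a unit vector. Suppose that
\[
\Psi(y_0+L\xi)\ge\Psi_*\exp(\eta\,e\cdot\xi-\eta^3)\qquad\text{for }|\xi|\le1 .
\]
Then $\Psi(y_0)\ge(1+\eta^2/100)\Psi_*$.
\end{ppn}

\begin{proof}
We argue for $T$. The same estimates hold for $T'$, by the same proof.

\smallskip\noindent\textbf{Step 1: a negatively curved model.} Put $\eps=e^{-\Psi_*}$. Write $y=y_0+L\xi$, $t=e\cdot\xi$ and $\xi'=\xi-te$, and define
\[
\psi=\Psi_*\Big(1+\eta t+\eta^2\big(\tfrac14t^2-\tfrac18|\xi'|^2+\tfrac1{64}\big)\Big),\qquad h=e^{-\psi},\qquad r=h^\beta .
\]
For $|\xi|\le1$ we have $\eps^{1+2\eta}\le h\le\eps^{1-2\eta}$ and $|\partial\psi|\le\Psi_*^2$. The hypothesis gives
\begin{equation}\label{margin}
\Psi\ge\psi-\eta^2\Psi_*/50\quad(|\xi|\le1),\qquad\Psi\ge\psi+\eta^2\Psi_*/100\quad(\tfrac12\le|\xi|\le1).
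\end{equation}

Let $g_0$ be an even mollification of $g_*$ at scale $\eps$. Since $\partial g_*$ is log-Lipschitz,
\[
|g_0-g_*|\le\eps^2\Psi_*,\qquad|\partial(g_0-g_*)|\le\eps\Psi_*,\qquad|\partial^2g_0|\le\Psi_* .
\]
Use Lemma \ref{close} with $s=\eps^{1-3\eta}$, and mollify the scalar factors at scale $\eps$. For $|\xi|\le0.95$ and $j=1,2$ we obtain
\begin{equation}\label{model}
\sigma_j=b_j|g_0|^{1/2}(I+E_j)g_0^{-1},\qquad|E_j|\le\eps^{1+a},\qquad|\partial E_j|\le\eps^a .
\end{equation}
Here $b_j$ is smooth, $b_j^{\pm1}$ and $\partial b_j$ are bounded, and $|\partial^2b_j|\le C\eps^{\alpha-1}$.

Let $\omega$ be $\psi$ or $\beta\psi$. The sectional curvature of $e^{2\omega}g_0$ on a plane $\Pi$ is
\[
e^{-2\omega}\big(K_{g_0}(\Pi)-\tr_\Pi\nabla^2\omega-|\nabla\omega|_{\Pi^\perp}^2\big),
\]
and the Hessian of $e^\omega$ in this metric is $e^\omega(\nabla^2\omega+|\nabla\omega|^2g_0-d\omega\otimes d\omega)$. Now
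\[
\partial^2\psi=\tfrac14\eta^2\Psi_*L^{-2}(3e\otimes e-I),\qquad\partial\psi=\eta\Psi_*L^{-1}(e+O(\eta)).
\]
If the projection of $e$ on $\Pi$ has squared length at least $5/6$, then $\tr_\Pi\nabla^2\omega\ge c\beta\eta^2\Psi_*L^{-2}$. This dominates $|K_{g_0}|\le C\Psi_*$, since $L\le\eta^2$ and $\eta\ll\beta$. Otherwise the gradient term dominates, since it is quadratic in $\Psi_*$. The Hessian is treated in the same way. Thus
\begin{equation}\label{curv}
-\Psi_*^5e^{-2\omega}\le K_{e^{2\omega}g_0}\le-e^{-2\omega},\qquad\Hess_{e^{2\omega}g_0}e^\omega\ge e^\omega g_0 .
\end{equation}

\smallskip\noindent\textbf{Step 2: shrinking the support.} We claim that for any fixed $\mu_0>0$ and small $\eps$,
\begin{equation}\label{crude}
|Tu(y)|\le\exp(2\eps^{-1/2})\sup_{B(y,\mu_0r(y))}|u|\qquad(|\xi|\le0.9).
\end{equation}
Consider the joint solution $\tilde K(x,y)=T(G_1(x,\cdot))(y)$. By \eqref{margin} it is defined, and bounded by $\eps^{-n}$, for $|x-y|>2r\eps^{-\beta\eta^2/50}$. When $|\xi|\ge1/2$ the same is true for $|x-y|>2r\eps^{\beta\eta^2/100}$. Formula \eqref{defT} holds with $\tilde K$ in place of $K$.

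Let $d'$ be the distance of $r^{-2}g_0$, and let $f=\eps^{\beta(1+2\eta)}/r$, so that $\eps^{4\beta\eta}\le f\le1$. We slide with
\[
d'(x,y)^2+\mu_1(f(x)+f(y))
\]
from the level $\eps^{-\beta\eta}$ to the level $10\mu_1$, where $\mu_1$ is a small constant. By \eqref{curv}, $d'^2$ is convex, and the Hessian of the whole function is at least $c\mu_1\eps^{4\beta\eta}I$. By \eqref{model}, Lemma \ref{hartogs} applies with $\theta=\eps^{4\beta}$, if $\beta$ is small compared with $a$. The slices in $x$ are exteriors of convex sets. The total loss is $\exp(\eps^{-C\beta})\le\exp(\eps^{-1/2}/2)$, and \eqref{crude} follows from \eqref{defT}.

\smallskip\noindent\textbf{Step 3: a pair of kernels.} Let $G=h^{-2}g_0$, with distance $d$ and $\Theta=d^2/2$. Norms and integrals now refer to $G$. With $m_j=(b_jh^{n-2})^{-1/2}$, put
\[
\LL_j=m_j\diver_G\big(m_j^{-2}(I+E_j)\nabla_G\,m_j\big),\qquad\mathsf T=m_2^{-1}Tm_1 .
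\]
Then $\mathsf T$ maps $\LL_1$-solutions to $\LL_2$-solutions. The operators have the form \eqref{pert}, with $|E_j|+|\nabla E_j|+|q_j|\le\eps^{1+a/2}$.

Proposition \ref{pair} applies with $Y=\{|\xi|\le0.9\}$ and
\[
\gamma=\eps^{1+3\eta},\qquad\kappa=\eps^{2-5\eta},\qquad R=\eps^{-1+\beta/2}.
\]
To check the exit time, note that $f=e^\psi$ satisfies $f''\ge\eps^{2+4\eta}f$ along geodesics, by \eqref{curv}, and varies by a factor less than $1/\eps$.

Put $R_y=r(y)/h(y)$, so that $\eps^{-1/2}\le R_y\le R$. Let $\mu$ be a small constant, and take $\mu_0=\mu/100$ in \eqref{crude}. Choose cutoffs $\chi_i$ on balls of radius $\eps^3$ with centres $y_i$, supported in $|\xi|\le0.7$, with sum $1$ on $|\xi|\le0.6$.

For $y$ near $y_i$, \eqref{crude} bounds $\mathsf Tu(y)$ by the $L^2$ norm of $u$ on $\{d(\cdot,y_i)<\mu R_{y_i}/2\}$. The Riesz representative $k_i(\cdot,y)$ in the space of $L^2$ solutions on that ball has norm at most $\exp(3\eps^{-1/2})$, and it solves $\LL_2k_i=0$. If $|\xi(y_i)|\ge0.52$, we use the weight $e^{-\Theta(\cdot,y_i)}$ in this construction. By \eqref{margin} we then get $\|e^\Theta k_i\|\le\eps^{-C}$. Interior estimates give the same bounds for $\nabla_yk_i$, up to a power of $\eps$.

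Let $K_2=\sum\chi_ik_i$. For $|\xi|<0.6$ the function $\LL_2K_2(\cdot,y)$ annihilates $\LL_1$-solutions. So its Green potential $K'$ is supported in $d\le\mu R_y$, and $\LL_1K'=-\LL_2K_2$. Let $K_1=\chi_0(y)K'$, where $\chi_0=1$ on $|\xi|\le0.55$ and $\chi_0$ is supported in $|\xi|<0.6$. The pair $v^0=e^\Theta(K_1,K_2)$ satisfies
\[
P_1v_1^0+P_2v_2^0=F:=e^\Theta(1-\chi_0)\LL_2K_2,\qquad\|F\|\le\eps^{-C}.
\]

\smallskip\noindent\textbf{Step 4: the minimal pair.} Let $\mathcal T=\{|\xi|<0.9,\ d<R_y\}$. Minimise the $L^2(\mathcal T)$ norm of
\[
v=v^0+(-P_2w,P_1w)
\]
over $w\in H^2_0(\mathcal T)$. A minimiser exists by \eqref{est1}. As $P_1$ and $P_2$ commute, it satisfies $\mathcal Dv=(F,0)$ in $\mathcal T$. So $v\in H^2_{\rm loc}$ by ellipticity. Put $N=\|v\|$. We shall show that $N\le\eps^{-C}$.

Let $\mathcal T_1=\{|\xi|\le0.7,\ d\le R_y/2\}$, and let $\omega=\mu R_y^2\omega_0(d^2/R_y^2)$. Here $\omega_0\ge0$ is a cutoff equal to $1$ on $[0,1/16]$ and to $0$ on $[1/4,\infty)$. On the support of $K_2$ we have $\Theta-\omega\le-\mu/(2\eps)$, so $\|e^{-\omega}v_2^0\|\le1$. Apply \eqref{est1} for each $y$, with the weight $\Theta-\omega$ if $|\xi|\le0.7$ and with the weight $\Theta$ otherwise. Since $P_1w=v_2-v_2^0$, we get
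\[
\|w\|_{L^2(\mathcal T\setminus\mathcal T_1)}\le C(N+1).
\]
Outside $\mathcal T_1$ we have $P_1w=v_2$ and $P_2w=-v_1$. So Caccioppoli's inequality bounds $\|\nabla w\|+\|\la d\ra w\|$ by $CR(N+1)$ on a slightly smaller set.

Outside $\mathcal T_1$ we also have $(P_1^*P_1+P_2^*P_2)w=0$. Test this against $\chi^2w$, where $\chi$ vanishes near $\mathcal T_1$, $|\nabla\chi|+|\nabla^2\chi|\le\eps^{1/3}$ and $|\nabla\chi|^2\le\eps^{1/3}\chi$. Together with \eqref{est1}, this gives
\[
\|\nabla(\chi w)\|+\|\la d\ra\chi w\|+\sum_j\|\chi P_jw\|\le C\eps^{1/3}\big\||\nabla w|+\la d\ra|w|\big\|_{L^2(\operatorname{supp}\chi)} .
\]
Let $\mathcal T_2=\{|\xi|\le0.8,\ d\le0.7R_y\}$. The gap between $\mathcal T_1$ and $\mathcal T\setminus\mathcal T_2$ has width at least $c\eps^{-1/2}$. So we may repeat this estimate any fixed number of times, and
\[
\|v\|_{L^2(\mathcal T\setminus\mathcal T_2)}\le\eps^{10}(N+1).
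\]

Now apply \eqref{est2} to $\chi v$, where $\chi\in C_c^\infty(\mathcal T)$ equals $1$ on a neighbourhood of $\mathcal T_2$ of width $1$. Interior estimates for $\mathcal Dv=0$ bound the commutator by $CR\eps^{10}(N+1)$. Hence $\gamma N\le\eps^{-C}+CR\eps^{10}(N+1)$, and so $N\le\eps^{-C}$.

\smallskip\noindent\textbf{Step 5: conclusion.} For almost every $y$ with $|\xi|<0.6$, the kernel $e^{-\Theta}v_2(\cdot,y)$ still represents $\mathsf T$. Indeed, it differs from $K_2$ by $\LL_1$ of a function in $H_0^2$. Cauchy--Schwarz and interior estimates for $Tu$ now give
\[
|Tu(y)|\le\eps^{-C}\|u\|_{y,C'h(y_0)}\qquad(|y-y_0|\le\eps^{\beta/3}).
\]
Apply Lemma \ref{finite} with $C'h(y_0)$ in place of $h$ and with $\delta=\eta^2/1000$. Since $\psi(y_0)=(1+\eta^2/64)\Psi_*$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We may assume that $y_n\ge-|y|^2/4$ on $B_1\setminus V$. Let $\rho(y)=\frac1{10}-y_n-|y|^2$. For $\lambda\ge4/\eta$, define $f$ on $\R$ by
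\[
(\log f)'=\min(\lambda,4f/\eta),\qquad f(0)=1 .
\]
Then $\log f$ is convex and $\lambda$-Lipschitz. Also $f\le1/2$ on $(-\infty,-\eta/4]$, and $f\ge\lambda\eta/4$ on $[\eta/4,\infty)$. We claim that
\begin{equation}\label{slide}
\Psi\ge\Psi_0f(\rho-t)\quad\text{on }B_1,\qquad\text{for all }t\ge0 .
\end{equation}
This is clear for large $t$. It suffices to show that \eqref{slide}, for a given $t$, implies the same inequality with an extra factor $1+\eta^2/100$. For then $t$ can be decreased by a fixed amount.

The stronger inequality is trivial at $y_0$ if $y_0\in V$, or if $f_0:=f(\rho(y_0)-t)\le1/2$. In the remaining case $|y_0|<0.4$ and $7/8\le|\partial\rho(y_0)|\le2$. Put
\[
\Psi_*=\Psi_0f_0,\qquad\lambda_0=\min(\lambda,4f_0/\eta),\qquad L=\frac{\eta}{\lambda_0|\partial\rho(y_0)|},\qquad e=\frac{\partial\rho(y_0)}{|\partial\rho(y_0)|}.
\]
Then $1/\Psi_*\le L\le\eta^2$ and $\lambda_0L^2\le\eta^3$. By the convexity of $\log f$, \eqref{slide} gives the hypothesis of Proposition \ref{improve}. This proves the claim.

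Take $t=0$ and let $\lambda\to\infty$. Then $\Psi=\infty$ near $0$. By Lemma \ref{close}, $\sigma_2=c_*\sigma_1$ there. Both matrices are divergence free in the harmonic coordinates, so $c_*$ is constant. It equals $1$ on $V$. Since $n\ge3$, we conclude that $g_1=g_2$.
\end{proof}

\section{Uniqueness for Partial Data}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose a point of $\Gamma$ at which $g_1$ is regular. Extend $g_1$ across the boundary near that point by a higher order reflection, which preserves regularity. By Lemma \ref{bdry}, after a $C^{2,\alpha}$ change of boundary chart on $M_2$, the two metrics agree to first order along $\Gamma$ there. We can therefore attach the same open cap $U$ to $M_1$ and $M_2$ along a small disc $\Gamma_0\Subset\Gamma$. This gives compact manifolds $N_1,N_2$ with $C^{1,\alpha}$ metrics that agree on $U$.

Let $G_j$ be their Dirichlet Green functions. If $f\in C_c^\infty(U)$, the trace of $G_1f$ on $\partial M_1$ is supported in $\overline{\Gamma_0}$. Replace $G_1f$ on $M_1$ by the $g_2$-harmonic function with the same trace. Since the data agree, the result is $G_2f$. Thus $G_1=G_2$ on $U\times U$.

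Fix a ball $U_0\Subset U$, and let $\mathcal G_j(x)$ be the functional $f\mapsto G_jf(x)$ on $C_c^\infty(U_0)$. It is continuous on $N_j$, and it vanishes exactly on the boundary. Unique continuation and the singularity of $G_j$ show that $\mathcal G_j$ is injective in the interior. They also show that the differentials of the functions $G_jf$ span the cotangent space at interior points outside $U$.

Let $W\subset N_1^{\rm int}$ be the largest connected open set containing $U$ on which $F=\mathcal G_2^{-1}\circ\mathcal G_1$ is defined and is a $C^2$ local isometry. By unique continuation, $G_1(x,y)=G_2(Fx,Fy)$ on $W\times W$.

Let $p\in\partial W$ be an interior point. As $x\to p$ in $W$, the points $F(x)$ converge to the unique $p'$ with $\mathcal G_2(p')=\mathcal G_1(p)$. This point is interior and lies outside $U$. Choose $f_1,\dots,f_n$ so that $u=(G_1f_k)$ is a chart at $p$, and put $v=(G_2f_k)$. The Gram matrices of $du$ at $p$ and of $dv$ at $p'$ agree by continuity, so $v$ is a chart at $p'$. The map $\iota=v^{-1}\circ u$ is $C^{2,\alpha}$ and extends $F$. If $\iota$ is an isometry near $p$, then unique continuation gives $\mathcal G_2\circ\iota=\mathcal G_1$ there, and so $p\in W$.

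By hypothesis, there is a connected dense open set of regular points in $N_1^{\rm int}$ that contains $U$. If $W$ did not contain it, a small coordinate ball in $W$ would touch $\partial W$ at a regular point $p$. Theorem \ref{local}, applied to $g_1$ and $\iota^*g_2$, would then give $p\in W$, a contradiction. So $W$ is dense. At any remaining point, $\iota$ is an isometry by continuity. Hence $W=N_1^{\rm int}$.

The map $F$ is injective and open. Its image is closed in $N_2^{\rm int}$, because $\mathcal G_j$ vanishes exactly on the boundary. So $F$ is onto. It is the identity on $U$, and thus restricts to an isometry of the interiors of $M_1$ and $M_2$. This extends to their completions $M_1$ and $M_2$.

Finally, let $f\in C_c^\infty(\Gamma)$. The harmonic functions $u_1^f$ and $u_2^f\circ F$ have the same Cauchy data on $\Gamma_0$, so they are equal. Hence $f=f\circ F$ on $\partial M_1$ for all such $f$, and $F|_\Gamma=\mathrm{id}$.
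\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\delta(g,g')$ be the infimum of the logarithms of the bi-Lipschitz constants of homeomorphisms $(M,g)\to(M,g')$ that fix $\Gamma$. It is continuous under uniform convergence of the metrics. By Arzel\`a--Ascoli, it vanishes only if there is an isometry fixing $\Gamma$.

Fix a smooth metric $\bar g$, and let $\mathcal K_k$ be the set of metrics $g'\ge\bar g/k$ with $\|g'\|_{C^{1,1/k}}\le k$. This set is compact in $C^1$. Let $\mathcal U_k$ consist of those $g\in\mathcal M^\alpha$ such that $\delta(g,g')<1/k$ for every $g'\in\mathcal K_k$ with the same data as $g$.

The data depend continuously on the metric. By compactness, the complement of $\mathcal U_k$ is closed. By Theorem \ref{thm1}, $\mathcal U_k$ contains all smooth metrics, so it is dense. Any $g'$ as in the statement lies in $\mathcal K_k$ for all large $k$. Hence $\mathcal U=\bigcap_k\mathcal U_k$ has the required property.
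\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The metrics $g_j=\gamma_j^{2/(n-2)}g$ have the same data and are regular everywhere. By Lemma \ref{bdry}, $\gamma_1$ and $\gamma_2$ agree to first order on $\Gamma$. So no change of chart is needed in the proof of Theorem \ref{thm1}, and we may take $N_1=N_2$ with $g$ extended smoothly. Then $F$ is a conformal map of $g$ that is the identity on $U$. Such a map is smooth \cite{fer} and is determined by its $2$-jet at a point \cite{kob}. Thus $F=\mathrm{id}$ and $\gamma_1=\gamma_2$.
\end{proof}

\appendix
\section{}

The first lemma is a form of Bers' theorem \cite{bers}.

\begin{lem}\label{bers}
Let $L=\sigma^{kl}\partial_k\partial_l$ be elliptic with Lipschitz coefficients, and let $0<\delta\le1/2$. Let $p$ be a homogeneous polynomial of degree $k$ that is harmonic for $\sigma(y)$. Then there is a solution $u_{p,y}$, linear in $p$ and defined on a ball about $y$ whose radius depends only on $k$, $\delta$ and the bounds on $\sigma$, such that
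\[
|\partial^i(u_{p,y}(x)-p(x-y))|\le C|p||x-y|^{k+1-\delta-i},\qquad i\le2 .
\]
For $k\le1$ we take $u_{p,y}=p(\cdot-y)$. Moreover, for each $m$ and small $t$, a solution with $|u|\le1$ on $B(y,t)$ satisfies
\[
u=\sum_{k\le m}u_{p_k,y}+O\big((|x-y|/t)^{m+1/2}\big),\qquad|p_k|\le Ct^{-k}.
\]
\end{lem}

\begin{proof}
Take $y=0$ and $\sigma(0)=I$. Let $C_b^i$ be the space of functions that are $O(|x|^b)$, with the corresponding scaled $C^{i,1/2}$ bounds on dyadic annuli. For non-integer $b>0$, the Newtonian potential minus its Taylor polynomial of degree $\lfloor b\rfloor$ is a bounded right inverse of $\Delta:C_b^2\to C_{b-2}^0$. The operator $L-\Delta$ maps $C_b^2$ to $C_{b-1}^0$. A Neumann series on a small ball gives $u_{p,0}$.

For the expansion, rescale to $t=1$. If a solution is $O(|x|^{k-\delta})$, then it lies in $C_{k-\delta}^2$ by Schauder estimates, and its Laplacian lies in $C_{k-1-\delta}^0$. So it is a harmonic function plus an element of $C_{k+1-\delta}^2$. Hence it equals $p_k+O(|x|^{k+1-\delta})$. Subtract $u_{p_k,0}$ and use induction on $k$.
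\end{proof}

The second lemma is the first order case of boundary determination; compare \cite{leu}.

\begin{lem}\label{bdry}
If two $C^{1,\alpha}$ metrics have the same data on $\Gamma$ and $n\ge3$, then near any point of $\Gamma$ they agree to first order along $\Gamma$ in suitable $C^{2,\alpha}$ boundary charts. These charts coincide on $\Gamma$.
\end{lem}

\begin{proof}
For each metric, the trace theorem in H\"older spaces gives a $C^{2,\alpha}$ chart whose $x_n$-curves agree to second order with the normal geodesics. In this chart
\[
g_j=\hat g_j(x')+dx_n^2+x_nk_j(x')+O(x_n^{1+\alpha}),
\]
with $k_j$ tangential. Let $u_0=\chi\,e^{\tau(i\xi\cdot x'-|\xi|_{\hat g_j}x_n)}$, where $\chi$ is a real cutoff. Then $L_ju_0$ is the sum of a function that is $O((\tau+\tau^2x_n)e^{-c\tau x_n})$ and the divergence of a field that is $O((1+\tau x_n)e^{-c\tau x_n})$. By Hardy's inequality, $\|L_ju_0\|_{H^{-1}}=O(\tau^{-1/2})$. So the harmonic function with the same trace as $u_0$ has the same energy as $u_0$, up to $O(\tau^{-1})$.

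The leading term of this energy is $\tau\int\chi^2|\xi|_{\hat g_j}|\hat g_j|^{1/2}dx'$. It determines $|\hat g_j|\hat g_j^{-1}$, and so $\hat g_1=\hat g_2=\hat g$. Now $u_0$ is the same for both metrics, and $\int(\sigma_1-\sigma_2)\nabla u_0\cdot\nabla\bar u_0\to0$. With $k=k_1-k_2$, this says that
\[
\int\chi^2|\xi|_{\hat g}^{-2}\big((\tr k)|\xi|_{\hat g}^2-k(\xi^\sharp,\xi^\sharp)\big)|\hat g|^{1/2}dx'=0
\]
for all $\chi$ and $\xi$. Hence $k=(\tr k)\hat g$. Since $n-1\ge2$, this forces $k=0$.
\end{proof}

\end{document}
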